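\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbH}{\mathbb H}
\newcommand{\ii}{\mathbf i}
\newcommand{\Gb}{\Gamma_{\frac\gamma2}}
\newcommand{\Sb}{S_{\frac\gamma2}}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\QA}{\mathrm{QA}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\BCLE}{\mathrm{BCLE}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\Weld}{\mathrm{Weld}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}

\begin{document}

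\title{Derivation of the boundary structure constants of conformal loop ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the boundary three-point and bulk-boundary structure constants of the boundary conformal loop ensembles, in both the simple and the non-simple regime. This covers the boundary-touching loops of $\CLE_{\kappa'}$ for $\kappa'\in(4,8)$, and in particular critical percolation. The structure constants are defined as joint moments of conformal radii. Up to explicit factors, they are the Ponsot--Teschner and Hosomichi functions of boundary Liouville theory, with the boundary cosmological constants replaced by the parameter of the ensemble. More generally, we realize the Ponsot--Teschner function with six independent parameters as the partition function of an SLE loop touching three boundary arcs. The proof shows that the pentagon identity for the Virasoro fusion kernel is the conformal welding of seven Liouville quantum gravity surfaces.
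\end{abstract}

\maketitle

\section{Introduction}

The conformal loop ensemble (CLE) describes, provably or conjecturally, the scaling limits of critical percolation and of the Ising, Potts and $O(n)$ models. One would like to solve it as a conformal field theory, and the first step is to find its structure constants. In the bulk, Ang, Cai, Sun and Wu \cite{ACSW} proved that the joint moments of the conformal radii of the loops separating three points are given by the imaginary DOZZ formula. Operators with legs are treated in \cite{ACJ}.

With a boundary, loop models have a continuous family of conformal boundary conditions \cite{JS}. Their probabilistic counterparts are the boundary conformal loop ensembles (BCLE) of Miller, Sheffield and Werner \cite{MSW}. The bulk one-point function of BCLE was computed in \cite{ASYZ,LSYZ}, and disk two-point functions of bulk operators are studied in \cite{DJNRS,JSW,CJSW}. A boundary theory has two further structure constants: the boundary three-point constant and the bulk-boundary constant. For Liouville conformal field theory (LCFT) they were derived by Ang, Remy, Sun and Zhu \cite{ARSZ}, who confirmed the formulas of Ponsot--Teschner \cite{PT02} and Hosomichi \cite{Hos}. To our knowledge, neither has been derived for CLE or BCLE with generic weights.

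In this paper we derive both. The same two special functions appear. This also addresses a question raised in \cite[Section 1.4.3]{ARSZ}, namely how the identities produced by conformal welding are related to the Moore--Seiberg relations. We find that the pentagon identity is a welding identity, and that one of its five fusion kernels is the structure constant of the loops.

\subsection{Main results}
Throughout we set
\[
\gamma\in(0,2),\qquad \kappa=\gamma^2,\qquad Q=\frac\gamma2+\frac2\gamma,\qquad \Delta_\beta=\frac\beta2\Big(Q-\frac\beta2\Big).
\]
We write $\Gb$ and $\Sb$ for the double Gamma and double sine functions. An expression containing signs $\pm$ stands for the product over all choices of signs. The triple $(i,j,k)$ is always a cyclic permutation of $(1,2,3)$.

BCLE is a conformally invariant collection of boundary-touching loops in the upper half plane $\bbH$, generated by a branching $\SLE_\kappa(\rho;\kappa-6-\rho)$ \cite{MSW}. We consider its true loops. The false loops are the true loops for the parameter $\kappa-6-\rho$ with the opposite orientation, so they are covered as well. Let $\kappa\in(2,4)$ and $\kappa'=16/\kappa$. We attach to each ensemble a weight $W\in(0,\frac\kappa2)$ and a number $\chi$:
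\begin{equation}\label{eq:W}
\begin{array}{lll}
\BCLE_\kappa(\rho),\ \rho\in(-2,\kappa-4): & W=\rho+2, & \chi=\frac2\gamma;\\[3pt]
\BCLE_{\kappa'}(\rho'),\ \rho'\in(\frac{\kappa'}2-4,\frac{\kappa'}2-2): & W=\kappa-2+\frac{\kappa\rho'}4, & \chi=\frac\gamma2.
\end{array}
\end{equation}
The boundary-touching loops of $\CLE_{\kappa'}$ are the case $\rho'=0$. For any $W\in(0,\frac\kappa2)$ we put
\begin{equation}\label{eq:wp}
w=\frac{2+W}\gamma\in\Big(\frac2\gamma,Q\Big),\qquad p=\frac{w-Q}2 .
\end{equation}

Let $\cL$ be a boundary-touching loop and $x\in\R\setminus\cL$. Take the component of $\bbH\setminus\cL$ adjacent to $x$, and double it by reflection across its boundary interval. Let $r(x)$ be a quarter of the conformal radius of the doubled domain seen from $x$. If $\psi$ maps the component onto $\bbH$, sending $x$ to $0$ and the ends of the interval to $1$ and $\infty$, then $r(x)=1/|\psi'(x)|$.

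Fix $x_1<x_2<x_3$, and let $I_i$ be the boundary arc between $x_j$ and $x_k$ that avoids $x_i$. By planarity at most one true loop touches all three arcs. Let $\mathsf Y$ be the event that such a loop exists, and define for this loop the M\"obius invariant quantities
\[
R_i=r(x_i)\,\frac{|x_j-x_k|}{|x_i-x_j||x_i-x_k|}\in(0,1].
\]
As in \cite{ACSW}, the three-point structure constant is the joint moment of these radii.

For $\beta=(\beta_1,\beta_2,\beta_3)$, write $\bar\beta=\beta_1+\beta_2+\beta_3$ and $y_i=\frac14(\beta_j+\beta_k-\beta_i)$. Define
\begin{align}
E(\beta;s_1,s_2,s_3)&=\int_0^\infty\frac{\prod_{i=1}^3\Sb(\frac Q2-y_i\pm s_i\pm\ii\tau)}{\Sb(\pm2\ii\tau)}\,d\tau,\label{eq:E}\\
F(\beta;p_1,p_2,p_3)&=\frac{E(\beta;p_1,p_2,p_3)}{\Gb(\frac{\bar\beta}2-Q)}\prod_{i=1}^3\frac{\Gb(\frac{\beta_i}2\pm p_j\pm p_k)}{\Gb(Q-2y_i)}.\label{eq:F}
\end{align}
The integral converges when $\Re\bar\beta>2Q$ and $\Re(\frac Q2-y_i\pm s_i)>0$, and is continued meromorphically.

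\begin{theorem}\label{thm:three}
Consider either ensemble in \eqref{eq:W}. If $|\Re\beta_i-Q|<2w-Q$ for $i=1,2,3$, then
\[
\E\Big[\prod_{i=1}^3R_i^{\Delta_{\beta_i}-1}\,\Big|\,\mathsf Y\Big]=\frac{F(\beta;p,p,p)}{F(\gamma,\gamma,\gamma;p,p,p)}.
\]
\end{theorem}

This determines the joint law of $(R_1,R_2,R_3)$. The edge of the strip corresponds to the power $-W(W+2-\frac\kappa2)/\kappa$. For $\CLE_{\kappa'}$ this is $-(\frac8{\kappa'}-1)$, in agreement with the boundary touching exponent.

Next fix $z\in\bbH$ and $x\in\R$. Let $\mathsf T$ be the event that $z$ is surrounded by a true loop $\cL$, and let $\CR(z)$ be the conformal radius of $\bbH\setminus\cL$ seen from $z$. Set
\[
R_z=\frac{\CR(z)}{|z-\bar z|},\qquad R_x=r(x)\,\frac{|z-\bar z|}{|z-x|^2}.
\]
Both are bounded. With $\lambda=Q-\alpha$, define by meromorphic continuation
\begin{align}
I(\lambda,\beta;s)&=\int_0^\infty\cosh(2\pi\lambda\tau)\,\Sb\Big(\frac Q2-\frac\beta4\pm s\pm\ii\tau\Big)d\tau,\label{eq:I}\\
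B(\alpha,\beta)&=\frac{\Gb(\chi\pm\lambda)\,\Gb(\frac\beta2\pm2p)\,\Sb(\frac\beta2)}{\Gb(\frac\beta2\pm\lambda)}\,I(\lambda,\beta;p).\label{eq:B}
\end{align}

\begin{theorem}\label{thm:bb}
Consider either ensemble in \eqref{eq:W}. If $|\Re\alpha-Q|<\chi$ and $|\Re\beta-Q|<2w-Q$, then
\[
\E\Big[R_z^{2\Delta_\alpha-2}R_x^{\Delta_\beta-1}\,\Big|\,\mathsf T\Big]=\frac{B(\alpha,\beta)}{B(\gamma,\gamma)}.
\]
\end{theorem}

Our third result allows a different boundary condition on each arc. In Definition~\ref{def:m} we build from $\SLE_\kappa(\underline\rho)$ curves a conformally invariant measure $\fm_{W_1,W_2,W_3}$ on loops. Its samples touch the arc $I_i$ in the manner of an $\SLE_\kappa(W_i-2)$. Let $w_i,p_i$ be given by \eqref{eq:wp}.

\begin{theorem}\label{thm:six}
Let $\kappa\in(0,4)$ and $W_1,W_2,W_3\in(0,\frac\kappa2)$. There is a constant $C\in(0,\infty)$, not depending on $\beta$, such that
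\[
\int\prod_{i=1}^3R_i^{\Delta_{\beta_i}-1}\,d\fm_{W_1,W_2,W_3}=C\,F(\beta;p_1,p_2,p_3)
\]
whenever $|\Re\beta_i-Q|<w_j+w_k-Q$ for $i=1,2,3$. In particular $\fm_{W_1,W_2,W_3}$ is finite. For $\BCLE_\kappa(\rho)$, the law of the true loop touching the three arcs, given $\mathsf Y$, is proportional to $\fm_{W,W,W}$.
\end{theorem}

\subsection{Overview of the proof}
\begin{itemize}
\item[Step 1] We weld three quantum triangles and three thin quantum disks around a central quantum disk. At each of the six junctions the weights add up to an insertion of charge zero. The result is therefore a quantum triangle with an independent loop.
\item[Step 2] The area of the central disk enters through a Bessel function, which is a positive mixture of exponentials of the boundary length. The mixing measure is $d\tau/\Sb(\pm2\ii\tau)$. By \cite{ARSZ}, the welding becomes an integral identity whose only unknown is the moment we want.
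\item[Step 3] The unknown does not depend on the three boundary cosmological constants. We move them to a point where all four Liouville three-point functions in the identity are products of double Gamma functions. There the constants may be negative, and we use positivity to continue the Laplace transforms.
\item[Step 4] We transfer the result to BCLE with the welding theorems of \cite{LSYZ}.
\end{itemize}
Extracting conformal radii from a welding identity is the method of Ang, Holden and Sun \cite{AHS24}, and adding marked points to a welding one at a time follows Sun and Yu \cite{SY}. What is new here is the seven-piece welding, its identification with the pentagon identity, and the evaluation in Step 3.

\subsection{Connection with the fusion and modular kernels}\label{sec:kernels}
Let $H(\beta;s)$ be the Ponsot--Teschner function, written in \eqref{eq:H} below, and let $\Upsilon(x)^{-1}=\Gb(x)\Gb(Q-x)$. Comparing \eqref{eq:F} with \eqref{eq:H} gives
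\begin{equation}\label{eq:FH}
F(\beta;p)=\frac{\Gb(Q)}{2\pi}\Lambda^{\frac{\bar\beta-2Q}{2\gamma}}\;H(\beta;p)\;\Upsilon\big(\tfrac{\bar\beta}2-Q\big)\prod_{i=1}^3\Upsilon(2y_i)\,\Gb(Q-\beta_i)\,\Gb\big(\tfrac{\beta_i}2\pm p_j\pm p_k\big).
\end{equation}
Up to factors depending on one $\beta_i$ at a time, $F$ is thus the boundary three-point function of LCFT divided by the DOZZ formula. Likewise $I$ is the integral in Hosomichi's formula; see \eqref{eq:G}. These two functions are the Virasoro fusion and modular kernels up to normalization \cite[Section 1.3]{ARSZ}.

After inserting Theorem~\ref{thm:six} and \eqref{eq:FH}, the welding identity \eqref{eq:pentagon} expresses $H(\beta;p)H(\beta;s)$ as an integral of three functions $H$. This is the pentagon identity, whose known proof uses the modular double of $U_q(\mathfrak{sl}_2)$ \cite{PT01,TV}. We do not use that result. In our derivation four of the five kernels are partition functions of quantum triangles, and the fifth is the partition function of the loop.

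\subsection{Outlook and perspective}
Fusion and modular kernels for central charge $c\le1$ are related to those for $c\ge25$ by the Virasoro--Wick rotation of \cite{RT}, and boundary $c\le1$ Liouville theory is studied by the bootstrap in \cite{BGPT}. We expect $F$ and $B$ to match the $c\le1$ kernels after normalization, but we have not carried out this comparison. We do not treat $\kappa=4$, and we do not compute $\mathbb P[\mathsf Y]$. For unequal $W_i$ we expect $\fm_{W_1,W_2,W_3}$ to describe the loop model of \cite{JS} with three different boundary conditions, but we prove no such identification.

\subsection{Outline of the paper}
Section~\ref{sec:def} collects the inputs and defines $\fm_{W_1,W_2,W_3}$. Section~\ref{sec:weld} proves the welding identities, and Section~\ref{sec:proof} proves the theorems. Appendix~\ref{app} contains the facts on special functions. The letter $C$ denotes positive finite constants that depend only on $\gamma$ and the weights $W_i$, and $C_\alpha$ may also depend on $\alpha$. Both may change from line to line.

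\section{Definitions and inputs}\label{sec:def}

\subsection{Liouville fields and quantum surfaces}
We use the Liouville fields $\LF^{(\beta_l,v_l)_l}$ on $\bbH$ with boundary insertions, and $\LF^{(\alpha,\ii),(\beta,0)}$, normalized as in \cite[Section 2.2]{ARSZ}. They are M\"obius covariant with weight $\Delta_\beta$ at a boundary insertion and $2\Delta_\alpha$ at a bulk insertion. An insertion of charge $0$ has no effect. Sampling a point from quantum length or area amounts to adding an insertion of charge $\gamma$ and integrating its position against Lebesgue measure \cite[Section 2]{AHS24}. We write $A$ for quantum area, $L$ for quantum length, and $M[f]=\int f\,dM$.

Let $\cT(\beta_1,\beta_2,\beta_3)$ be the law of the quantum surface defined by $\LF^{(\beta_1,0),(\beta_2,1),(\beta_3,\infty)}$. For $\beta_i<Q$ it is a constant multiple of a quantum triangle of \cite{ASY}. Let $\cM(U)$ be the two-pointed quantum disk of weight $U>0$ \cite{AHS23}, and put
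\[
\beta(U)=\gamma+\frac{2-U}\gamma,\qquad h(U)=1-\Delta_{\beta(U)}=\frac{(U-2)(U+2-\kappa)}{4\kappa}.
\]
Note that $\beta(2)=\gamma$, $\beta(\kappa+2)=0$ and $\beta(\kappa-W)=w$.

For $U>\frac\kappa2$, adding a boundary point to $\cM(U)$ gives a constant multiple of $\cT(\beta(U),\beta(U),\gamma)$ \cite[Proposition 2.18]{AHS24}. Let $\QD_n$ be $\cM(2)$ with $n-2$ further boundary points, the $n$ points being cyclically ordered.

For $W<\frac\kappa2$, the disk $\cM(W)$ is a chain. One samples $T$ from a constant multiple of Lebesgue measure and concatenates the points of a Poisson process of intensity $\mathrm{Leb}_{[0,T]}\times\cM(\kappa-W)$. The pinched annulus $\QA(W)$ is defined in the same way, except that $T$ has law $dT/T$ and the chain is closed up into a ring.

\subsection{The Liouville structure constants}
Set
\[
c=\Big(\sin\frac{\pi\gamma^2}4\Big)^{-1/2},\qquad \mu(s)=c\cos(\pi\gamma s),\qquad \Lambda=\frac{\pi(\frac\gamma2)^{2-\frac{\gamma^2}2}\Gamma(\frac{\gamma^2}4)}{\Gamma(1-\frac{\gamma^2}4)} .
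\]
Our $s$ is $\sigma-\frac Q2$ in the notation of \cite{ARSZ}. Define
\begin{align}
H(\beta;s)&=2\pi\Lambda^{\frac{2Q-\bar\beta}{2\gamma}}\,\frac{\Gb(2Q-\frac{\bar\beta}2)}{\Gb(Q)}\prod_{i=1}^3\frac{\Gb(2y_i)}{\Gb(Q-\beta_i)}\;E(\beta;s),\label{eq:H}\\
G(\alpha,\beta;s)&=4\pi\,2^{\Delta_\beta-2\Delta_\alpha}\Lambda^{\frac{2\lambda-\beta}{2\gamma}}\,\frac{\Gb(Q-\frac\beta2\pm\lambda)\Gb(\frac\beta2)\Gb(Q-\frac\beta2)}{\Gb(\lambda)\Gb(\alpha)\Gb(Q-\beta)\Gb(Q)}\;I(\lambda,\beta;s).\label{eq:G}
\end{align}
Appendix~\ref{app} explains why these are the formulas of Ponsot--Teschner and Hosomichi.

\begin{theorem}[{\cite[Theorems 1.1--1.3]{ARSZ}}]\label{thm:ARSZ}
Suppose that the boundary cosmological constants below are positive, with $s_i,s,t\in\ii\R\cup(-\frac1{2\gamma},\frac1{2\gamma})$.
\begin{enumerate}
\item If $\beta_i<Q$ and $\bar\beta>2Q$, then $\cT(\beta)[e^{-A-\sum\mu(s_i)L_i}]=H(\beta;s)$. Here $L_i$ is the length of the side opposite to the $i$th vertex.
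\item If $\alpha,\beta<Q$ and $\alpha+\frac\beta2>Q$, then $\LF^{(\alpha,\ii),(\beta,0)}[e^{-A-\mu(s)L}]=G(\alpha,\beta;s)$.
\item If $W\in(0,\frac\kappa2)$, then $\cM(W)[e^{-A-\mu(s)L-\mu(t)L'}]=C\,\Sb(\frac w2\pm s\pm t)$, where $L,L'$ are the two side lengths.
\end{enumerate}
\end{theorem}

Part (3) follows from the Poisson description of the chain. Its left side is a constant divided by $\cM(\kappa-W)[1-e^{-A-\mu(s)L-\mu(t)L'}]$, which is a multiple of the reflection coefficient at $w$.

We also need the area of a disk with prescribed boundary lengths. Disintegrate $\QD_n$ over its $n$ arc lengths and $\LF^{(\alpha,\ii),(\gamma,0)}$ over its total length, and let $\ell$ be the total length in both cases. For $\alpha\in(\frac\gamma2,Q)$, by \cite{ARS} and \cite[Section 5.2]{ARSZ},
\begin{align}
\QD_n(\ell_1,\dots,\ell_n)[e^{-A}]&=\frac C\ell K_{4/\gamma^2}(c\ell)=C\int_0^\infty e^{-\mu(\ii\tau)\ell}\,\frac{d\tau}{\Sb(\pm2\ii\tau)},\label{eq:QD}\\
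\LF^{(\alpha,\ii),(\gamma,0)}(\ell)[e^{-A}]&=C_\alpha K_{2\lambda/\gamma}(c\ell)=C_\alpha\int_0^\infty e^{-\mu(\ii\tau)\ell}\cosh(2\pi\lambda\tau)\,d\tau.\label{eq:FZZ}
\end{align}
The integral forms follow from $K_\nu(x)=\int_0^\infty e^{-x\cosh u}\cosh(\nu u)\,du$. For \eqref{eq:QD} one integrates by parts and uses $1/\Sb(\pm2\ii\tau)=4\sinh(\pi\gamma\tau)\sinh(4\pi\tau/\gamma)$. Without the factor $e^{-A}$, the mass of $\QD_n(\ell_1,\dots,\ell_n)$ is $C\ell^{-1-4/\gamma^2}$.

The following form of Landau's theorem lets us leave the range of positive constants.

\begin{lemma}\label{lem:landau}
Let $M$ be a positive measure on $\R^n$. Let $f$ be holomorphic near a connected open set $\mathcal U\subset\R^n$. If $\int e^{-\mu\cdot\ell}M(d\ell)=f(\mu)$ on a nonempty open subset of $\mathcal U$, then this holds on all of $\mathcal U$.
\end{lemma}

\begin{proof}
The set of points near which the identity holds is open. Let $\mu_0\in\mathcal U$ be a limit of such points $\mu_1$. Cauchy's estimates for $f$ give $\int\ell_a^{2m}e^{-\mu_1\cdot\ell}M(d\ell)\le K(2m)!\,\varepsilon^{-2m}$, with $K$ and $\varepsilon$ independent of $\mu_1$, $a$ and $m$. By H\"older's inequality the integral converges, and is analytic, in a ball around $\mu_1$ whose radius does not depend on $\mu_1$. For $\mu_1$ close to $\mu_0$ this ball contains $\mu_0$.
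\end{proof}

\subsection{Conformal welding}
Welding is always done according to quantum length, after disintegrating over the lengths of the glued arcs and integrating over them.

\begin{theorem}[{\cite[Theorem 2.2]{AHS23}, \cite[Theorem 1.2]{ASY}}]\label{thm:weld}
Let $U,V,V'>\frac\kappa2$ and $W>0$. Put $\cM(U)$ on the left of the interface. The following hold up to multiplicative constants.
\begin{enumerate}
\item Welding $\cM(U)$ to $\cM(W)$ gives $\cM(U+W)$ with an independent $\SLE_\kappa(U-2;W-2)$.
\item Welding $\cM(U)$ to $\cT(\beta(V),\gamma,\beta(V'))$, along the side opposite to the charge $\gamma$, gives $\cT(\beta(U+V),\gamma,\beta(U+V'))$ with an independent curve. In $(\bbH,0,1,\infty)$ the curve is an $\SLE_\kappa(U-2;V-2,V'-V)$ from $0$ to $\infty$ with force points $0^-;0^+,1$, weighted by $|\varphi'(1)|^{-h(2+V'-V)}$. Here $\varphi$ maps the domain to the right of the curve onto $\bbH$ and fixes $0,1,\infty$.
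\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{LSYZ}]\label{thm:LSYZ}
Consider either ensemble in \eqref{eq:W}. Let $\nu$ be the law of the loop around a bulk point, restricted to $\mathsf T$. Let $\QD_{1,0}$ be the quantum disk with one bulk marked point.
\begin{enumerate}
\item In the simple case, $\QD_{1,0}$ with an independent sample of $\nu$ equals
\[
C\int_0^\infty\ell\,\Weld\big(\QA(W;\ell),\QD_{1,0}(\ell)\big)\,d\ell,
\]
where the welding is uniform and $\ell$ is the inner boundary length of the annulus.
\item In the non-simple case the same holds with two changes. The inner boundary of the annulus is forested, and it is welded to a generalized quantum disk according to generalized length.
\item For $|\lambda|<\chi$, the moment $\E[R_z^{2\Delta_\alpha-2}\mid\mathsf T]$ is a constant multiple of $\sin(2\pi\lambda p)/\sin(\pi\lambda/\chi)$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are the main results of Sections 4 and 5 of \cite{LSYZ}. Any forest on the outer boundary is attached independently on both sides of the identity and has been discarded. Part (3) is their formula for conformal radii in our notation.

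We use only two facts about generalized surfaces; see \cite{ASYZ,ACSW2}. A forested arc of quantum length $\ell$ has generalized length $\ell^{4/\gamma^2}Y$, where $Y$ is a positive stable variable independent of the surface. Generalized disks with boundary length $t$ have mass a power of $t$, equal to $Ct^{-2-\gamma^2/4}$ when there are no marked points.

\subsection{The SLE loop touching three arcs}
A \emph{covariant family} with weights $U_1,\dots,U_n>\frac\kappa2$ assigns to counterclockwise ordered points $v_1,\dots,v_n\in\partial\bbH$ a measure $\fn(v)$ on tuples of curves, such that
\[
f_*\fn(v)=\prod_l|f'(v_l)|^{h(U_l)}\,\fn(f(v))
\]
for all M\"obius maps $f$ of $\bbH$. At $\infty$ we use the coordinate $-1/v$.

Suppose that two consecutive points, say $v_1$ and $v_2$, have the same weight $U$. Place them at $0$ and $\infty$, so that the other points are negative. For a curve $\eta$ from $0$ to $\infty$ avoiding $(-\infty,0)$, let $\psi$ map the domain to its left onto $\bbH$, fixing $0$ and $\infty$. Set
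\[
\fn_\eta=\prod_{l\ge3}|\psi'(v_l)|^{h(U_l)}\;\psi^{-1}_*\,\fn(0,\infty,\psi(v_3),\dots,\psi(v_n)).
\]
By covariance this does not depend on the choice of $\psi$. We define two operations on covariant families.
\begin{itemize}
\item[$\mathsf D_W$:] Sample $\eta$ as in Theorem~\ref{thm:weld}(1), and then the other curves from $\fn_\eta$. The weights at $0$ and $\infty$ become $U+W$.
\item[$\mathsf T_{V,V'}$:] Add a point of weight $2$ at $1$. Sample $\eta$ as in Theorem~\ref{thm:weld}(2), and then the other curves from $\fn_\eta$. The weights at $0$ and $\infty$ become $U+V$ and $U+V'$.
\end{itemize}
In both cases the result extends uniquely to a covariant family with the new weights.

\begin{definition}\label{def:m}
Start with six points $a_1,b_1,a_2,b_2,a_3,b_3$ of weight $2$, no curves, and unit mass. For each $i$, apply $\mathsf T_{\kappa-W_j,\kappa-W_k}$ to $(a_i,b_i)$ and call the new point $x_i$. Now $b_j$ and $a_k$ both have weight $\kappa+2-W_i$. For each $i$, apply $\mathsf D_{W_i}$ to $(b_j,a_k)$. The six curves form a loop. Integrating over the positions of the $a_i$ and $b_i$ against Lebesgue measure defines $\fm_{W_1,W_2,W_3}$.
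\end{definition}

At the end the $a_i,b_i$ have weight $\kappa+2$ and the $x_i$ have weight $2$. Since $h(\kappa+2)=1$ and $h(2)=0$, the measure is conformally invariant. The curve from $a_i$ to $b_i$ cuts off $x_i$, and the curve from $b_j$ to $a_k$ bounces along $I_i$.

\section{The welding identities}\label{sec:weld}

\subsection{Changing and adding insertions}
The first lemma is the reweighting argument of \cite[Section 4]{AHS24} and \cite[Section 4]{ARS}.

\begin{lemma}\label{lem:change}
Suppose that a Liouville field with an independent curve measure is the welding of several pieces. Suppose that one piece is a Liouville field with an insertion $(\gamma,v)$ away from the interfaces. Let $\psi$ be the conformal map from that piece, as it sits in the welded surface, to its own embedding, and assume that $\psi$ is determined by the curves and marked points.

If $v$ is a boundary point, the identity remains true when the charge at $v$ is changed to $\beta<Q$ on both sides and the curve measure is weighted by $|\psi'(v)|^{1-\Delta_\beta}$. If $v$ is a bulk point and the new charge is $\alpha<Q$, the weight is $|\psi'(v)|^{2-2\Delta_\alpha}$.
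\end{lemma}

\begin{proof}
We recall the computation for a boundary point. Let $\phi$ be the welded field and $X$ the field of the piece, so that $X\circ\psi=\phi-Q\log|\psi'|$. Multiply both sides by $\varepsilon^{(\beta^2-\gamma^2)/4}e^{(\beta-\gamma)X_\varepsilon/2}$, where $X_\varepsilon$ is the average of $X$ on the semicircle of radius $\varepsilon$ around $\psi(v)$. By Girsanov's theorem, outside this semicircle $X$ becomes the Liouville field with charge $\beta$.

Given the curves, the same theorem applies to $\phi$. The semicircle now has conformal radius $\varepsilon/|\psi'(v)|$, which produces the extra factor
\[
|\psi'(v)|^{\frac{\beta^2-\gamma^2}4-\frac{Q(\beta-\gamma)}2}=|\psi'(v)|^{1-\Delta_\beta}.
\]
Let $\varepsilon\to0$. The bulk case is identical.
\end{proof}

For a covariant family $\fn$ with $n\ge3$, let $\langle\fn\rangle$ be the law of the marked, curve-decorated quantum surface sampled from
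\[
|v_1-v_2||v_2-v_3||v_3-v_1|\int\LF^{(\beta(U_l),v_l)_l}\times\fn(v)\,dv_4\cdots dv_n .
\]
Since $h(U)+\Delta_{\beta(U)}=1$, the measure $\LF\times\fn\,dv_1\cdots dv_n$ is M\"obius invariant, and $\langle\fn\rangle$ is its quotient by Haar measure. Hence $\langle\fn\rangle$ does not depend on which three points are fixed, nor on where they are.

\begin{lemma}\label{lem:glue}
Suppose $U_1=U_2=U$. Welding $\cM(W)$ to $\langle\fn\rangle$ along the arc $(v_1,v_2)$ gives a constant multiple of $\langle\mathsf D_W\fn\rangle$. Welding $\cT(\beta(V),\gamma,\beta(V'))$ along that arc gives a constant multiple of $\langle\mathsf T_{V,V'}\fn\rangle$.
\end{lemma}

\begin{proof}
Start from Theorem~\ref{thm:weld}, and sample $n-2$ ordered points from quantum length on the free side of $\cM(U)$. Up to constants, this piece becomes
\[
\int\LF^{(\beta(U),0),(\beta(U),\infty),(\gamma,-1),(\gamma,v_l)_{l\ge4}}\,dv_4\cdots dv_n.
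\]
The welded surface acquires $n-2$ insertions of charge $\gamma$ on $(-\infty,0)$, with positions integrated against Lebesgue measure. In the first case these positions are taken modulo dilations. The curve is still independent of the field.

Apply Lemma~\ref{lem:change} to change these charges to $\beta(U_3),\dots,\beta(U_n)$. The curve measure is weighted by $\prod_{l\ge3}|\psi'(v_l)|^{h(U_l)}$, where $\psi(v_3)=-1$. Finally, decorate the left piece by curves sampled from $\fn$, which depends only on the marked points of that piece. The left piece is now $\langle\fn\rangle$. In the welded surface the measure of the new curves given $\eta$ is $\fn_\eta$, as claimed.
\end{proof}

\subsection{The seven-piece welding}
For $\beta_i<Q$, let $\cN_\beta$ be the law of the following ring. Take independent triangles $\cT_i$ with vertex charges $w_j,\beta_i,w_k$ in counterclockwise order, and independent chains $\cM(W_i)$. Attach them end to end in the cyclic order
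\[
\cT_1,\ \cM(W_3),\ \cT_2,\ \cM(W_1),\ \cT_3,\ \cM(W_2),
\]
so that a vertex of charge $w_i$ is attached to $\cM(W_i)$. The inner boundary consists of one side of each chain and of the sides opposite to the $\beta_i$. Write $\fm=\fm_{W_1,W_2,W_3}$.

\begin{proposition}\label{prop:seven}
Welding $\QD_6$ to the six inner arcs of $\cN_\beta$ gives
\[
C\;\cT(\beta)\times\prod_{i=1}^3R_i^{\Delta_{\beta_i}-1}\,\fm,
\]
with $C$ independent of $\beta$.
\end{proposition}

\begin{proof}
First let $\beta=(\gamma,\gamma,\gamma)$. The measure $\QD_6$ is a multiple of $\langle\fn\rangle$ for the initial family of Definition~\ref{def:m}. Weld the three triangles first and the three chains afterwards. In this order, the two ends of the arc being glued have equal weights at every step. So Lemma~\ref{lem:glue} applies six times and produces the final family of Definition~\ref{def:m}.

Use $x_1,x_2,x_3$ as the three fixed points. The six other points have charge $\beta(\kappa+2)=0$, so the field does not depend on their positions. Integrating over them gives $C\,\cT(\gamma,\gamma,\gamma)\times\fm$.

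Now apply Lemma~\ref{lem:change} at each $x_i$. The weight is $r(x_i)^{\Delta_{\beta_i}-1}$. By M\"obius covariance, the surface defined by $\LF^{(\beta_i,x_i)_i}$ has law
\[
\prod_i\Big(\frac{|x_j-x_k|}{|x_i-x_j||x_i-x_k|}\Big)^{\Delta_{\beta_i}}\cT(\beta).
\]
These factors turn $r(x_i)$ into $R_i$.
\end{proof}

\subsection{Comparison with BCLE}
\begin{proposition}\label{prop:BCLE}
Let $W_1=W_2=W_3=W$. For $\BCLE_\kappa(\rho)$, the law of the true loop touching the three arcs, restricted to $\mathsf Y$, is $C\fm$. For $\BCLE_{\kappa'}(\rho')$, the law of $(R_1,R_2,R_3)$ restricted to $\mathsf Y$ is $C$ times its law under $\fm$.
\end{proposition}

\begin{proof}
In Theorem~\ref{thm:LSYZ}, divide both sides by the quantum area surrounded by the loop and forget the bulk point. The left side becomes an unmarked quantum disk with the counting measure on the true loops of an independent BCLE. Add three ordered boundary points from quantum length, and restrict to the event that the loop separates them from each other. The left side is now $C\,\cT(\gamma,\gamma,\gamma)$ times the law of the loop on $\mathsf Y$.

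On the right side, the three points lie in three different beads of $\QA(W)$. By the Mecke formula, these beads are independent samples of $\cM(\kappa-W)$ with an extra boundary point, that is, of $C\,\cT(w,\gamma,w)$. They cut the circle of length $T$ into intervals of lengths $T_1,T_2,T_3$. The measure $dT/T$, times Lebesgue measure for the three positions, becomes $dT_1\,dT_2\,dT_3$. So the rest of the ring consists of three independent chains $\cM(W)$, and the ring has law $C\cN_{(\gamma,\gamma,\gamma)}$.

In the simple case, the uniform welding of the inner disk is the welding of $\QD_6$ along the six arcs. The claim follows from Proposition~\ref{prop:seven}.

In the non-simple case, let $\ell$ be the inner quantum length of the ring. Integrating out the forest and the generalized disk weights the ring by
\[
C\,\E\big[(\ell^{4/\gamma^2}Y)^{-1-\gamma^2/4}\big]=C\ell^{-1-4/\gamma^2}.
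\]
This is the weight obtained by integrating out $\QD_6$. Change the charges at the $x_i$ to $\beta_i\in(\gamma,Q)$ by Lemma~\ref{lem:change}, and integrate $e^{-L}$, where $L$ is the outer length. We get
\[
\cT(\beta)[e^{-L}]\;\E\Big[1_{\mathsf Y}\prod_iR_i^{\Delta_{\beta_i}-1}\Big]=C\,\cN_\beta\big[\ell^{-1-4/\gamma^2}e^{-L}\big].
\]
By Proposition~\ref{prop:seven}, the same equation holds for $\fm$ with another constant. Since $\gamma^2>2$ we have $\bar\beta>2Q$, so $0<\cT(\beta)[e^{-L}]<\infty$. The two Mellin transforms are therefore proportional on an open set, and so are the two laws.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{The boundary three-point constant}
\begin{proof}[Proof of Theorems~\ref{thm:three} and~\ref{thm:six}]
Write $Z(\beta)=\int\prod_iR_i^{\Delta_{\beta_i}-1}d\fm$. We first take all $\beta_i$ slightly below $Q$. Then $\bar\beta>2Q$ and $\beta_i+w_j+w_k>2Q$. Moreover each $y_i$ is close to $\frac Q4$, so $y_i\in(0,\frac1\gamma)$.

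\medskip\noindent\emph{The integral identity.}
Let $L_i$ be the quantum length of $I_i$. Integrate $e^{-A-\sum\mu(s_i)L_i}$ against both sides of Proposition~\ref{prop:seven}. Areas and lengths add under welding. By \eqref{eq:QD}, the central disk contributes a mixture over $\tau$ of $e^{-\mu(\ii\tau)\ell}$, and this factorizes over the six pieces of the ring. Tonelli's theorem and Theorem~\ref{thm:ARSZ} give, for small $s_i>0$,
\begin{equation}\label{eq:pentagon}
Z(\beta)\,H(\beta;s)=C\int_0^\infty\prod_{i=1}^3\Big[H(\beta_i,w_j,w_k;\ii\tau,s_k,s_j)\,\Sb\Big(\frac{w_i}2\pm s_i\pm\ii\tau\Big)\Big]\frac{d\tau}{\Sb(\pm2\ii\tau)}.
\end{equation}

We claim that \eqref{eq:pentagon} holds on the convex set
\[
\mathcal U=\Big\{s\in\big(0,\tfrac1\gamma\big)^3:\ s_j+s_k<Q-\tfrac{\beta_i}2\text{ for all }i\Big\}.
\]
In terms of Laplace transforms, the identity is an equality between integrals of positive functions, so it is valid for all real $\mu(s_i)$. It remains to identify each transform. The map $s\mapsto\mu(s)$ is an analytic diffeomorphism on $(0,\frac1\gamma)$. Since $s_i<\frac1\gamma<\frac{w_i}2<Q-\frac{w_i}2$, Lemma~\ref{lem:entire} shows that the four functions $H$ are holomorphic near $\mathcal U$ for each $\tau$. So are the double sine factors. Lemma~\ref{lem:landau}, applied to each of the seven factors, proves the claim.

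\medskip\noindent\emph{The evaluation.}
Take $s=(y_1,y_2,y_3)$. Then $s_j+s_k=\frac{\beta_i}2<Q-\frac{\beta_i}2$, so $s\in\mathcal U$, and Lemma~\ref{lem:degenerate} applies to all four functions $H$. For the outer triangle we use
\[
\Sb\big(\tfrac{\beta_2}2+y_3\pm y_1\big)=\Sb(\beta_2)\Sb(2y_3),\qquad \Sb\big(\tfrac{\beta_3}2+y_2\pm y_1\big)=\Sb(\beta_3)\Sb(2y_2),
\]
and obtain
\begin{equation}\label{eq:outer}
H(\beta;y)=C\Lambda^{-\frac{\bar\beta}{2\gamma}}\,\Gb\big(\tfrac{\bar\beta}2-Q\big)\prod_{i=1}^3\frac{\Gb(Q-2y_i)}{\Gb(\beta_i)}.
\end{equation}
For the three inner triangles, with $w_i=Q+2p_i$, we obtain
\begin{equation}\label{eq:corner}
H(\beta_i,w_j,w_k;\ii\tau,y_k,y_j)=\frac{C\Lambda^{-\frac{\beta_i}{2\gamma}}\,\Gb(\frac{\beta_i}2\pm p_j\pm p_k)}{\Gb(\beta_i)\,\Sb(\frac{w_j}2+y_j\pm\ii\tau)\,\Sb(\frac{w_k}2+y_k\pm\ii\tau)}.
\end{equation}
Each index $i$ occurs in two of these denominators. As $\Sb(x)\Sb(Q-x)=1$,
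\begin{equation}\label{eq:cancel}
\frac{\Sb(\frac{w_i}2\pm y_i\pm\ii\tau)}{\Sb(\frac{w_i}2+y_i\pm\ii\tau)^2}=\Sb\Big(\frac Q2-y_i\pm p_i\pm\ii\tau\Big).
\end{equation}
The right side of \eqref{eq:pentagon} is therefore
\[
C\Lambda^{-\frac{\bar\beta}{2\gamma}}\,E(\beta;p)\prod_{i=1}^3\frac{\Gb(\frac{\beta_i}2\pm p_j\pm p_k)}{\Gb(\beta_i)}.
\]
Dividing by \eqref{eq:outer}, which is positive and finite, gives $Z(\beta)=CF(\beta;p)$.

\medskip\noindent\emph{The full range.}
By Lemma~\ref{lem:entire}, $F(\beta;p)$ is an entire function times
\[
\prod_i\Gb\big(\tfrac{\beta_i}2\pm p_j\pm p_k\big)\,\Gb\big(Q-\tfrac{\beta_i}2\pm p_j\pm p_k\big).
\]
It is thus holomorphic for $|\Re\beta_i-Q|<w_j+w_k-Q$. The function $Z$ is a Laplace transform in the variables $\Delta_{\beta_i}$. Lemma~\ref{lem:landau} extends the identity to $\beta_i\in(2Q-w_j-w_k,Q)$, a range that contains $\gamma$. Since $R_i\le1$ and $\Re\Delta_\beta\ge\Delta_{\Re\beta}$, the integral $Z$ converges and is holomorphic on the whole product of strips, and the identity holds there.

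Together with Proposition~\ref{prop:BCLE}, this proves Theorem~\ref{thm:six}. Theorem~\ref{thm:three} follows from the same proposition on dividing by the value at $\beta=(\gamma,\gamma,\gamma)$.
\end{proof}

\subsection{The bulk-boundary constant}
\begin{proof}[Proof of Theorem~\ref{thm:bb}]
By conformal invariance take $z=\ii$ and $x=0$, so that $R_x=2r(0)$. We first take $\beta\in[\gamma,Q)$ and $\alpha$ slightly below $Q$.

\medskip\noindent\emph{An auxiliary loop.}
Weld $\cM(\kappa-W)$ to one side of $\cM(2)$, and $\cM(W)$ to the other side. By Theorem~\ref{thm:weld}(1), applied twice, the result is $C\cM(\kappa+2)$ with an independent pair of curves. Add a point from quantum area in the middle piece, and a point from quantum length on the free side of $\cM(\kappa-W)$. Since $\beta(\kappa+2)=0$, sending these two points to $\ii$ and $0$ gives $\LF^{(\gamma,\ii),(\gamma,0)}\times\fm'$ for some measure $\fm'$ on loops.

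The outer pieces are now $C\,\cT(w,\gamma,w)$ and $\cM(W)$. Given the lengths of its two arcs, the middle piece is $C\,\LF^{(\gamma,\ii),(\gamma,0)}(\ell)$, where $\ell$ is their sum \cite[Section 3]{ARS}. Change the two charges to $\alpha$ and $\beta$ by Lemma~\ref{lem:change}, and set
\[
Z_0(\alpha,\beta)=\int R_z^{2\Delta_\alpha-2}R_x^{\Delta_\beta-1}\,d\fm'.
\]
As for \eqref{eq:pentagon}, but using \eqref{eq:FZZ}, we get
\begin{equation}\label{eq:modular}
2^{-\Delta_\beta}Z_0(\alpha,\beta)\,G(\alpha,\beta;s)=C_\alpha\int_0^\infty\cosh(2\pi\lambda\tau)\,H(\beta,w,w;\ii\tau,s,s)\,\Sb\Big(\frac w2\pm s\pm\ii\tau\Big)d\tau .
\end{equation}
All factors are holomorphic near $0<s<\min(\frac1\gamma,\frac Q2-\frac\beta4)$. By Lemma~\ref{lem:landau} we may therefore take $s=\frac\beta4$.

At this point, \eqref{eq:fourier} gives $2I(\lambda,\beta;\frac\beta4)=\Sb(Q-\beta)\Sb(\frac\beta2\pm\lambda)$. Hence
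\[
G\big(\alpha,\beta;\tfrac\beta4\big)=C_\alpha2^{\Delta_\beta}\Lambda^{-\frac\beta{2\gamma}}\,\frac{\Gb(\frac\beta2\pm\lambda)\Gb(\frac\beta2)\Gb(Q-\frac\beta2)}{\Gb(\beta)}.
\]
By Lemma~\ref{lem:degenerate} and the cancellation \eqref{eq:cancel}, the right side of \eqref{eq:modular} equals
\[
C_\alpha\Lambda^{-\frac\beta{2\gamma}}\,\frac{\Gb(\frac\beta2\pm2p)\Gb(\frac\beta2)^2}{\Gb(\beta)}\,I(\lambda,\beta;p).
\]
Dividing, we find $Z_0(\alpha,\beta)=C_\alpha B(\alpha,\beta)$.

\medskip\noindent\emph{Comparison with BCLE.}
Let $Z(\alpha,\beta)$ be the expectation in the theorem. Add a boundary point in Theorem~\ref{thm:LSYZ}. By the Mecke formula the ring becomes $C\,\cT(w,\gamma,w)\times\cM(W)$, the same ring as for $\fm'$. Change the charges to $\alpha$ and $\beta$, and integrate out everything inside the ring.

Both for $\fm'$ and for BCLE, this weights the ring by $C_\alpha$ times a power of its inner length. The two powers agree, because in both cases the welded field is $\LF^{(\alpha,\ii),(\beta,0)}$, and the two sides of each identity scale in the same way when a constant is added to the field. Integrating $e^{-L}$, as in Proposition~\ref{prop:BCLE}, gives
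\[
Z(\alpha,\beta)=C_\alpha Z_0(\alpha,\beta)=C_\alpha B(\alpha,\beta).
\]

To find the last constant, set $\beta=\gamma$. The shift equation for $\Sb$ gives $\Sb(\frac1\gamma\pm p\pm\ii\tau)^{-1}=2\cos(\pi\gamma p)+2\cosh(\pi\gamma\tau)$. Therefore
\[
I(\lambda,\gamma;p)=\frac{\sin(2\pi\lambda p)}{2\gamma\sin(\pi\gamma p)\sin(2\pi\lambda/\gamma)}.
\]
For both values of $\chi$, the shift equations also give
\[
\frac{\Gb(\chi\pm\lambda)}{\Gb(\frac\gamma2\pm\lambda)}=\frac{\sin(2\pi\lambda/\gamma)}{\sin(\pi\lambda/\chi)}.
\]
So $B(\alpha,\gamma)$ is a constant multiple of $\sin(2\pi\lambda p)/\sin(\pi\lambda/\chi)$. By Theorem~\ref{thm:LSYZ}(3), the same is true of $Z(\alpha,\gamma)$. Hence $Z/B$ does not depend on $\alpha$.

By Lemma~\ref{lem:entire}, $B$ is holomorphic on the product of strips in the theorem. As before, Lemma~\ref{lem:landau} and the boundedness of $R_z$ and $R_x$ extend the identity to that domain. Finally $Z(\gamma,\gamma)=1$ fixes the constant.
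\end{proof}

\appendix
\section{Background on special functions}\label{app}

We use the normalizations of \cite[Appendix A.2]{ARSZ}. The function $\Gb$ has no zeros, and its poles are at $-\frac\gamma2\mathbb N-\frac2\gamma\mathbb N$, where $0\in\mathbb N$. We have $\Sb(x)=\Gb(x)/\Gb(Q-x)$, and $\Sb(x+a)=2\sin(\pi ax)\Sb(x)$ for $a\in\{\frac\gamma2,\frac2\gamma\}$.

We need two classical integrals:
\begin{align}
\int_0^\infty\frac{\prod_{l=1}^4\Sb(u_l\pm\ii\tau)}{\Sb(\pm2\ii\tau)}\,d\tau&=\frac{\prod_{l<m}\Sb(u_l+u_m)}{\Sb(u_1+u_2+u_3+u_4)},\label{eq:AW}\\
\int_\R e^{2\pi\lambda\tau}\,\Sb(u\pm\ii\tau)\,d\tau&=\Sb(2u)\,\Sb\big(\tfrac Q2-u\pm\lambda\big).\label{eq:fourier}
\end{align}
The first is the hyperbolic Askey--Wilson integral \cite{Rui,BRS}, valid for $\Re u_l>0$ and $\Re\sum u_l<Q$. The second is equivalent to \cite[Lemma 15]{PT01}, and is valid for $0<\Re u<\frac Q2-|\Re\lambda|$.

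For $\sum_{l=1}^4(f_l+g_l)=2Q$, consider the hyperbolic Barnes integral
\[
J(f,g)=\int\prod_{l=1}^4\Sb(f_l-r)\Sb(g_l+r)\,\frac{dr}{\ii},
\]
along a contour from $-\ii\infty$ to $\ii\infty$ that separates the two families of poles. Two facts about $J$ are known \cite{Rui,BRS,TV}. First, $J(f,g)/\prod_{l,m}\Gb(f_l+g_m)$ is entire. Second, with $2\xi=Q-g_4-f_2-f_3-f_4$,
\begin{equation}\label{eq:BRS}
J(f,g)=\prod_{l=2}^4\Sb(f_l+g_4)\prod_{l=1}^3\Sb(f_1+g_l)\int_0^\infty\frac{\prod_{l=2}^4\Sb(f_l+\xi\pm\ii\tau)\prod_{l=1}^3\Sb(g_l-\xi\pm\ii\tau)}{\Sb(\pm2\ii\tau)}\,d\tau.
\end{equation}

\subsection{The formulas of Ponsot--Teschner and Hosomichi}
Substitute $(\sigma_1,\sigma_2,\sigma_3)=\frac Q2+(s_2,s_3,s_1)$ in the Ponsot--Teschner formula of \cite{ARSZ}. It becomes
\[
2\pi\Lambda^{\frac{2Q-\bar\beta}{2\gamma}}\,\frac{\Gb(2Q-\frac{\bar\beta}2)\Gb(Q-2y_1)\Gb(2y_2)\Gb(Q-2y_3)}{\Gb(Q)\prod_i\Gb(Q-\beta_i)}\cdot\frac{J(f,g)}{\Sb(\frac{\beta_1}2+s_2\pm s_3)\Sb(\frac{\beta_3}2-s_2\pm s_1)},
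\]
where
\begin{align*}
f&=\Big(\tfrac{\beta_1+\beta_2}2-Q+s_2-s_1,\ \ \tfrac{\beta_2-\beta_1}2+s_2-s_1,\ \ -2s_1,\ \ 0\Big),\\
g&=\Big(Q-\tfrac{\beta_2}2+s_1+s_3,\ \ Q-\tfrac{\beta_2}2+s_1-s_3,\ \ Q-\tfrac{\beta_3}2+s_1-s_2,\ \ \tfrac{\beta_3}2+s_1-s_2\Big).
\end{align*}
Here $\xi=\frac Q2-y_1+s_1$, and the six parameters in \eqref{eq:BRS} are the numbers $\frac Q2-y_i\pm s_i$. Thus
\begin{equation}\label{eq:JE}
J(f,g)=\Sb(2y_1)\Sb(2y_3)\,\Sb\big(\tfrac{\beta_1}2+s_2\pm s_3\big)\Sb\big(\tfrac{\beta_3}2-s_2\pm s_1\big)\,E(\beta;s),
\end{equation}
which gives \eqref{eq:H}.

Let $\mathcal J_{\mathrm{Hos}}$ be the contour integral in Hosomichi's formula, at $\sigma=\frac Q2+s$. The transformation used in \cite[Section 4.3]{ARSZ} reads $\mathcal J_{\mathrm{Hos}}=2\Sb(\frac\beta2)^2I(\lambda,\beta;s)$. This gives \eqref{eq:G}.

\subsection{Poles and a product evaluation}
\begin{lemma}\label{lem:entire}
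The function
\[
\frac{E(\beta;s)}{\Gb(\frac{\bar\beta}2-Q)\prod_i\Gb(Q-2y_i)\,\Gb(Q-\frac{\beta_i}2\pm s_j\pm s_k)}
\]
is entire. In particular, if $\beta_i<Q$ and $\bar\beta>2Q$, then $H(\beta;s)$ is holomorphic in $s$ when $|\Re s_j|+|\Re s_k|<Q-\frac{\beta_i}2$ for all $i$. Moreover $B(\alpha,\beta)$ is holomorphic for $|\Re\lambda|<\chi$ and $|\Re\beta-Q|<2w-Q$.
\end{lemma}

\begin{proof}
The sixteen sums $f_l+g_m$ are
\begin{gather*}
\tfrac{\bar\beta}2-Q,\quad 2y_1,\quad Q-2y_2,\quad 2y_3,\quad \tfrac{\beta_1}2+s_2\pm s_3,\quad \tfrac{\beta_3}2-s_2\pm s_1,\\
Q-\tfrac{\beta_1}2+s_2\pm s_3,\quad Q-\tfrac{\beta_2}2\pm s_1\pm s_3,\quad Q-\tfrac{\beta_3}2-s_2\pm s_1.
\end{gather*}
By \eqref{eq:JE}, the function in the statement is exactly $J(f,g)/\prod\Gb(f_l+g_m)$, which is entire. If $\beta_i<Q$ and $\bar\beta>2Q$, then $0<2y_i<Q$, and the claim on $H$ follows.

For $s=p$, the integral $\mathcal J_{\mathrm{Hos}}$ converges at infinity when $\Re\beta<2w$. Its poles come from pinching of the contour, which occurs when $\frac\beta2\pm\lambda$ or $\frac\beta2$ is a pole of $\Gb$ \cite[Section 2.1]{ARSZ}. So $I(\lambda,\beta;p)/\Gb(\frac\beta2\pm\lambda)$ is holomorphic for $0<\Re\beta<2w$. The other factors of \eqref{eq:B} are holomorphic when $|\Re\lambda|<\chi$ and $2Q-2w<\Re\beta<2w$.
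\end{proof}

\begin{lemma}\label{lem:degenerate}
If $s_2+s_3=\frac{\beta_1}2$, then
\[
H(\beta;s)=\frac{2\pi\Lambda^{\frac{2Q-\bar\beta}{2\gamma}}\,\Gb(\frac{\bar\beta}2-Q)\,\Gb(Q-2y_1)\,\Gb(2y_2)\,\Gb(2y_3)}{\Gb(Q)\Gb(\beta_1)\Gb(Q-\beta_2)\Gb(Q-\beta_3)\,\Sb(\frac{\beta_2}2+s_3\pm s_1)\,\Sb(\frac{\beta_3}2+s_2\pm s_1)}.
\]
\end{lemma}

\begin{proof}
Since $y_2+y_3=\frac{\beta_1}2$, the parameters $\frac Q2-y_2+s_2$ and $\frac Q2-y_3+s_3$ add up to $Q$. Their factors in \eqref{eq:E} cancel. The four remaining parameters have sum $2Q-\frac{\bar\beta}2$, and \eqref{eq:AW} gives
\[
E(\beta;s)=\frac{\Sb(Q-\beta_1)\,\Sb(Q-2y_1)\,\Sb(\frac{\bar\beta}2-Q)}{\Sb(\frac{\beta_2}2+s_3\pm s_1)\,\Sb(\frac{\beta_3}2+s_2\pm s_1)}.
\]
The computation is valid on a nonempty open subset of the hyperplane, for instance near $\beta_1=\beta_2=\beta_3\in(\frac{2Q}3,Q)$ and $s=(0,y_2,y_3)$. It extends to the whole hyperplane by Lemma~\ref{lem:entire}. Substituting into \eqref{eq:H} gives the result.
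\end{proof}

\end{document}
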